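\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\T}{\mathsf T}
\newcommand{\X}{\mathsf X}
\newcommand{\rI}{\mathrm I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\arsinh}{arsinh}
\DeclareMathOperator{\dv}{div}

\title{\textbf{The classification of entire maximal hypersurfaces\\ in Schwarzschild spacetime}}
\author{Claude}
\date{Autonomous unpublished manuscript}

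\begin{document}
\maketitle

\begin{abstract}
\noindent We classify the entire maximal hypersurfaces of maximally extended Schwarzschild spacetime, with no hypothesis on symmetry, growth or gradient. Each of the two ends either converges to a cylinder of area radius $3m/2$, or is asymptotic to a model graph determined by a time translation and a boost parameter in the \emph{closed} unit ball. Apart from two pairs that are excluded by causality, every pair of such data belongs to exactly one entire maximal hypersurface. In particular, the maximal Cauchy hypersurfaces are parametrized by $(\overline{B^3}\times\R)^2$, and any two boost parameters generate a maximal foliation of the region where the area radius exceeds $3m/2$.
\end{abstract}

\tableofcontents

\section{Introduction}

Spacelike hypersurfaces of zero mean curvature, called \emph{maximal}, give one of the basic choices of time in General Relativity. In Minkowski spacetime this choice is completely understood. By the theorem of Calabi \cite{Ca} and Cheng--Yau \cite{CY}, the entire maximal hypersurfaces are the planes $t=b\cdot x+a$ with $|b|<1$. Hong--Yuan \cite{HY} showed that a maximal graph over an exterior domain of $\R^3$ is asymptotic to such a plane. The problem of finding a Bernstein theorem for asymptotically flat spacetimes goes back to Bartnik \cite{Ba89}; see also the discussion in \cite{Co}.

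Most of the work in curved spacetimes concerns existence. The Dirichlet problem was solved by Bartnik--Simon \cite{BS} in the flat case and by Bartnik \cite{Ba84,Ba88} in general. Asymptotically flat maximal slices were constructed by Bartnik \cite{Ba84}, Bartnik--Chru\'sciel--\'O~Murchadha \cite{BCM} and Chru\'sciel--Wald \cite{CW}. In Schwarzschild spacetime the spherically symmetric solutions are classical \cite{Re,Es,BM}, and some of them have a cylindrical (``trumpet'') end. The closest result to ours is the recent theorem of Cogo \cite[Theorem 1.2]{Co}. For each $\beta\in[0,1)$ it provides an entire maximal hypersurface through the bifurcation sphere, with two symmetric ends of the form $t=\beta x_1+O(\log|x|)$. That theorem is motivated as a step towards a Bernstein theorem, and it leaves open which other solutions exist and what determines them.

Here we give the complete list. It is larger than the flat case suggests, because the boost parameter may have length one.

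\subsection{Outline of the results}

By scaling we take the mass to be $m=1$. Let $(\mathfrak L,\mathfrak g)$ be the maximally extended Schwarzschild spacetime, with Kruskal--Szekeres coordinates $(\T,\X,\vartheta)$ and area radius $\hat r$. A smooth spacelike hypersurface is \emph{entire} if it is a graph $\T=f(\X,\vartheta)$ over all of $\R\times\Sp$. Every smooth spacelike Cauchy hypersurface is entire. In the exterior region $\rI=\{\X>|\T|\}$ we use the static time $t$ and isotropic coordinates $x$, and we put $r=|x|$. We identify the other exterior region $\rI'$ with $\rI$ by $\X\mapsto-\X$, which preserves the time orientation.

Given a unit vector $e\in\R^3$, we always write $s=e\cdot x$, $y=x-se$ and $\rho=|y|$.

\begin{definition}[\textbf{Model ends}]
Let $b=\beta e$ with $0\le\beta\le1$. Set $U_0=0$ and
\begin{align}
U_b&=\beta s+\frac{1+\beta^2}{\beta}\Big(\arsinh\frac s\rho-\arsinh\frac{s}{\gamma\rho}\Big),\quad \gamma=\frac1{\sqrt{1-\beta^2}}, &&\text{if }0<\beta<1,\label{Ub}\\
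U_b&=s+\int_{r-s}^{r+s}p(\zeta)\,d\zeta &&\text{if }\beta=1.\label{Ue}
\end{align}
Here $p\in C^\infty([0,\infty))$ is the solution, constructed in Lemma \ref{profile}, of
\begin{equation}\label{ode}
\big(\zeta(\zeta+4)p\big)'=1+2\zeta p^3 .
\end{equation}
\end{definition}

The correction in \eqref{Ub} extends smoothly across the axis and is homogeneous of degree zero, hence bounded. The one in \eqref{Ue} equals $\log\frac{r+s+4}{r-s+4}+O(1)$. In all cases $U_{-b}=-U_b$.

\begin{definition}[\textbf{Asymptotic data}]
Let $\mathcal E=\{(b,a)\in\R^3\times\R:|b|\le1\}\cup\{+\infty,-\infty\}$. An entire hypersurface $M$ has \emph{right datum} $(b,a)$ if $M\cap\rI$ is a graph $t=u(x)$ with $u-U_b\to a$ as $r\to\infty$. It has right datum $+\infty$ (respectively $-\infty$) if $\rI$ lies in its past (respectively future). The \emph{left datum} is defined in the same way with $\rI'$.
\end{definition}

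\begin{theorem}[\textbf{Main Theorem}]\label{main}
Every entire maximal hypersurface in $(\mathfrak L,\mathfrak g)$ has a right and a left datum, and the resulting map
\[
\{\text{entire maximal hypersurfaces}\}\longrightarrow(\mathcal E\times\mathcal E)\setminus\{(+\infty,-\infty),(-\infty,+\infty)\}
\]
is a bijection. All these hypersurfaces lie in $\{\hat r\ge3/2\}$, and $\hat r\to3/2$ along any end with datum $\pm\infty$. The Cauchy hypersurfaces among them are exactly those with two finite data.
\end{theorem}

By uniqueness, the hypersurface with data $(b,a)$ and $(-b,-a)$ is invariant under $(\T,\X)\mapsto(-\T,-\X)$, so it contains the bifurcation sphere. For $|b|<1$ this recovers \cite[Theorem 1.2]{Co}, with an explicit bounded term in place of $O(\log r)$. The foliations of the exterior in \cite[Corollary 1.3]{Co} have the following global counterpart.

\begin{corollary}[\textbf{Boosted maximal foliations}]\label{fol}
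Let $|b|,|b'|\le1$, and let $M_\tau$ be the maximal Cauchy hypersurface with data $(b,\tau)$ and $(b',\tau)$. The hypersurfaces $M_\tau$, $\tau\in\R$, are the level sets of a continuous time function on $\{\hat r>3/2\}$.
\end{corollary}

The main step in the proof concerns a single end.

\begin{theorem}[\textbf{Exterior Bernstein theorem}]\label{ext}
Let $t=u(x)$ be a maximal graph over $\{r\ge R_0\}$ in region $\rI$. There are unique $b\in\R^3$ with $|b|\le1$ and $a\in\R$ such that $u=U_b+a+o(1)$ as $r\to\infty$.
\end{theorem}

The difficulty is that no ellipticity bound is available, and none holds in the coordinates $x$ when $|b|=1$. We therefore view the graph from all boosted frames at once. After the Shapiro time delay is subtracted, as in the ultrarelativistic limit of Aichelburg--Sexl \cite{AS}, the metric is close to the flat one outside a tube, uniformly in the boost. We show that in each frame the graph is well approximated by Minkowskian area maximizers. If its slope is moderate in one frame, an excess decay iteration in the style of De Giorgi gives $|b|<1$. Otherwise a degree argument selects, for every Lorentz factor, a direction $e$ in which the graph is boosted even more than the frame. This bounds the oscillation of $u-U_e$ on arbitrarily large closed surfaces. Barriers around $U_e$ and the conservation of the Killing flux then finish the proof.

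The same flux gives the height estimate needed for existence. Solutions with $|b|=1$ do not degenerate because, owing to the bending of light, the exterior contains no null line. Uniqueness rests on the second variation argument of Brill--Flaherty \cite{BF}.

\medskip
\noindent\textbf{Structure of the work.} Section \ref{s2} collects notation and the results we quote. In Section \ref{s3} we construct the barriers and show that an end which stays close to a model converges to a translate of it. Theorem \ref{ext} is proved in Section \ref{s4}, and Theorem \ref{main} and Corollary \ref{fol} in Section \ref{s5}.

\section{Setup and preliminary results}\label{s2}

\subsection{The Schwarzschild spacetime}

We have $\mathfrak L=\{\T^2-\X^2<1\}\times\Sp$ and
\[
\mathfrak g=32\,\hat r^{-1}\mathrm e^{-\hat r/2}(-d\T^2+d\X^2)+\hat r^2g_{\Sp},\qquad \X^2-\T^2=(\hat r/2-1)\mathrm e^{\hat r/2}.
\]
The static isometry $\Theta_c$ multiplies $\X\pm\T$ by $\mathrm e^{\pm c/4}$. In region $\rI=\R\times\{r>1/2\}$ it is $t\mapsto t+c$, and
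\begin{equation}\label{tortoise}
\X\pm\T=\mathrm e^{(r_*\pm t)/4},\qquad r_*=r+2\log r+O(1)\quad(r\to\infty).
\end{equation}
There $\mathfrak g=N^2(-dt^2+n^2dx^2)$, with $N=\frac{2r-1}{2r+1}$ and $n=(1+\frac1{2r})^2/N$. The function $n$ is decreasing, and
\begin{equation}\label{n}
n^2=1+\frac4r+\nu,\qquad 0<\nu=\frac{15}{2r^2}+O(r^{-3}),\qquad \omega:=N^3n^2=1+\frac1r+O(r^{-2}).
\end{equation}

In the black hole $\{\T>|\X|\}$ we have $\mathfrak g=-k^{-1}d\hat r^2+k\,dt^2+\hat r^2g_{\Sp}$, where $k=2/\hat r-1$ and $t=2\log\frac{\T+\X}{\T-\X}$. The cylinder $\hat r=3/2$ is maximal. So are the nonconstant smooth solutions of
\[
(d\hat r/dt)^2=k^2\big(1-\hat r^4k/c^2\big),\qquad 0<c<c_*=\sqrt{27/16},
\]
see \cite{Re,Es,BM}. The equation $\hat r^4k=c^2$ has two roots $\hat r_1(c)<3/2<\hat r_2(c)$. Both tend to $3/2$ as $c\to c_*$, and $\hat r_1(c)\to0$ as $c\to0$. The \emph{inner solution} has maximum $\hat r_1(c)$ at $t=0$ and reaches $\hat r=0$ at finite values $\pm t_c$, which depend continuously on $c$ and tend to $0$ with $c$. The \emph{outer solution} has minimum $\hat r_2(c)$ at $t=0$. Since $|dt/d\hat r|=k^{-1}+O(1)$ as $\hat r\to2$, its closure is compact, with one boundary sphere on each of the horizons $\{\T=\pm\X\}$.

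\begin{lemma}\label{lines}
Let $M\subset\{\hat r\ge3/2\}$ be an achronal continuous graph over $\R\times\Sp$ that contains an inextendible null geodesic. Then one of $\rI,\rI'$ lies in the past of $M$ and the other in its future.
\end{lemma}

\begin{proof}
A null geodesic that meets the open black or white hole reaches $\hat r=0$. So the geodesic is a horizon generator, or it is nonradial and stays in one exterior region. In the second case $w=1/\hat r$ satisfies $w''+w=3w^2>0$ as a function of the angle, and $w\to0$ at each finite endpoint of the angular interval. By Sturm comparison this interval is longer than $\pi$. Two points at angle $\pi$ are joined by a family of rotated null geodesics, so the geodesic is not achronal. Hence it is a horizon generator. The chronological past of a generator contains one exterior region, and its future contains the other.
\end{proof}

\subsection{Maximal hypersurfaces}

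The operators $\nabla,\Delta,\dv$ are Euclidean, and $A\simeq B$ means $C^{-1}B\le A\le CB$. A graph $t=u(x)$ in $\rI$ is spacelike if $W_u^2:=n^2-|\nabla u|^2>0$. Its area is $\int\omega W_u\,dx$. Put
\begin{equation}\label{M}
J_u=\frac{\omega\nabla u}{W_u},\qquad \cM[u]=W_u^2\,(\Delta u+\nabla u\cdot\nabla\log\omega)-\tfrac12\nabla u\cdot\nabla W_u^2 .
\end{equation}
Then $\dv J_u=\omega W_u^{-3}\cM[u]$, and the graph is maximal if and only if $\cM[u]=0$. The operator $\cM$ is elliptic at spacelike functions and does not change when a constant is added to $u$. For a maximal graph, the outward \emph{flux} $\cF(u)$ of $J_u$ through $\partial B_L$ is independent of $L$.

In Minkowski space, a \emph{maximizer} on a ball is a $1$-Lipschitz function that maximizes $\int\sqrt{1-|Dg|^2}$ among $1$-Lipschitz functions with the same boundary values. We use the following results.

\begin{itemize}
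\item[(F1)] \cite{BS} All $1$-Lipschitz boundary data on a ball admit a maximizer. It is smooth and maximal away from the lightlike segments of its graph that join two boundary points. Locally uniform limits of maximizers are maximizers.
\item[(F2)] (Bartnik, see \cite[Theorem F]{Ec}) A function on $\R^3$ that is a maximizer on every ball is affine.
\item[(F3)] \cite[Section 3]{Ba88} Let achronal maximal graphs converge locally uniformly to a graph $M$ without boundary. If $M$ contains no null geodesic without endpoints in $M$, then $M$ is smooth, spacelike and maximal, and the convergence is smooth. The underlying interior gradient estimate depends only on local bounds for the metric and a time function. In particular the conclusion also holds when the metrics converge smoothly to the flat one and $M$ is part of a spacelike plane.
\item[(F4)] \cite[Section 4]{Ba88} In a globally hyperbolic spacetime, let $S$ be a compact acausal Lipschitz hypersurface with boundary and with precompact domain of dependence. Then $\partial S$ bounds an achronal maximal hypersurface, smooth and spacelike in its interior, which is a graph over $S$ along the integral curves of a timelike vector field.
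\end{itemize}

\section{Barriers in the asymptotically flat ends}\label{s3}

\begin{proposition}\label{bar}
For each $|b|\le1$ there are spacelike functions $V^\pm$, defined for large $r$, with
\[
V^\pm-U_b\to0\quad(r\to\infty),\qquad \mp\dv J_{V^\pm}\ge c\,r^{-5/2}\quad\text{for some }c>0 .
\]
\end{proposition}

\begin{proof}[Proof for $|b|<1$]
This case follows \cite{BCM} and \cite[Section 3]{Co}, except that we solve the linear equation explicitly. Let $\Delta_b=\partial_s^2+\gamma^{-2}\Delta_y$. If $h$ is homogeneous of degree zero, then \eqref{n} and \eqref{M} give
\[
\cM[\beta s+h]=\Delta_bh-\beta(1+\beta^2)\,\partial_sr^{-1}+O(r^{-3}).
\]
Off the axis, $\arsinh(s/\rho)$ is harmonic with $s$-derivative $1/r$. Hence $\Delta_b\arsinh(s/\rho)=\beta^2\partial_sr^{-1}$, while $\Delta_b\arsinh(s/(\gamma\rho))=0$. So $\cM[U_b]=O(r^{-3})$. For $\phi=(s^2+\gamma^2\rho^2)^{-1/4}$ we have $\Delta_b\phi=-\phi^5/4$. Thus $V^\pm=U_b\pm\phi$ satisfies $\cM[V^\pm]=\mp\phi^5/4+O(r^{-3})$.
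\end{proof}

\subsection{The lightlike boost}

\begin{lemma}\label{profile}
Equation \eqref{ode} has a solution $p\in C^\infty([0,\infty))$ with $1\le(\zeta+4)p\le9/8$, such that $\zeta p$ is analytic in $1/\zeta$ at infinity and tends to $1$. Set
\[
q=\zeta(1+2p),\qquad \mu=q'-1,\qquad d=1-\zeta p-\zeta p^2 .
\]
Then $d\simeq(1+\zeta)^{-1}$, and $\psi=-\log d$ satisfies $q\psi'=1-2\mu$ and
\begin{equation}\label{Sigma}
\Sigma:=4\mu^2-2\mu-2q\mu'+4d\,(\zeta\psi')'+2\zeta d\,\psi'^2\ge\frac2{(\zeta+4)^2}.
\end{equation}
\end{lemma}

\begin{proof}
For $Q=(\zeta+4)p$ the equation becomes $Q=1+\frac2\zeta\int_0^\zeta\tau(\tau+4)^{-3}Q^3d\tau$. Since
\[
\frac2\zeta\int_0^\zeta\frac{\tau\,d\tau}{(\tau+4)^3}=\frac{\zeta}{4(\zeta+4)^2}\le\frac1{64},
\]
the right side is a contraction on the continuous functions with $1\le Q\le2$, and the fixed point has $Q\le9/8$. The same map contracts on bounded holomorphic functions near $0$, so $Q$ is smooth there. The function $G=\zeta(Q-1)$ satisfies $0\le G\le\frac14(9/8)^3<\frac12$. In the variable $z=1/\zeta$ it solves the regular equation $G_z=-2(1+zG)^3(1+4z)^{-3}$, which gives the behaviour at infinity. Moreover $1-\zeta p=(4-G)/(\zeta+4)$, so
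\begin{equation}\label{dbound}
\frac4{\zeta+4}\ge d\ge1-pq\ge\frac{4-G-2Q^2}{\zeta+4}\ge\frac1{2(\zeta+4)}.
\end{equation}
Substituting $\zeta(\zeta+4)p'=1-4p-2\zeta p(1-p^2)$ into $d'$ and $q'$ gives
\[
(\zeta+4)\psi'=1+2p-4p^2\ge1,\qquad q\psi'=1-2\mu .
\]
Write $g=1+2p$, $\kappa=\zeta g'$, $B=\zeta\psi'$ and $A=gB=1-2\mu$. Then
\[
\zeta g^2+4d=\zeta+4,\qquad 3-2g=2\kappa+A,\qquad(\zeta+4)B'=4\psi'+\kappa(3-2g).
\]
So the first four terms of $\Sigma$ add up to
\[
A^2-A+\kappa A+(\zeta+4)B'=2\kappa^2-4pA+4\psi'=2\kappa^2+4(1-pq)\psi',
\]
and \eqref{Sigma} follows from \eqref{dbound}.
\end{proof}

In particular $q=\zeta+2+O(\zeta^{-1})$ and $1/d=c_1\zeta+O(1)$ with $c_1>0$, and both $\mu$ and $(\zeta\psi')'$ are $O(\zeta^{-2})$. These expansions may be differentiated.

\medskip\noindent\textbf{Parabolic coordinates.}
Fix a unit vector $e$, write $U=U_e$, and let $r\ge1$. We use the coordinates $\xi=r+s$ and $\eta=r-s$ of Coulomb scattering. They satisfy $|\nabla\xi|^2=2\xi/r$, $|\nabla\eta|^2=2\eta/r$, $\nabla\xi\cdot\nabla\eta=0$ and $\Delta\xi=\Delta\eta=2/r$. Put
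\[
Z=\nabla U\cdot\nabla,\qquad w_0=1+\frac4r-|\nabla U|^2,\qquad \ell=\psi(\xi)+\psi(\eta),\qquad\lambda=\mathrm e^{\ell/2}.
\]
Direct computation gives
\begin{equation}\label{basic}
Z=\frac{q(\xi)\partial_\xi-q(\eta)\partial_\eta}r,\qquad w_0=\frac{2(d(\xi)+d(\eta))}r,\qquad\Delta U=\frac{\mu(\xi)-\mu(\eta)}r=-\frac12Z\ell .
\end{equation}
The formula for $w_0$ holds for all $r>0$, so $U$ is spacelike on all of $\{r>1/2\}$ by \eqref{n}. We also have
\[
\lambda^2\simeq\rho^2+r,\qquad C^{-1}\lambda\le r\le C\lambda^2,\qquad1+\min(\xi,\eta)\simeq\lambda^2/r,\qquad w_0\simeq\lambda^{-2}.
\]
For a positive weight $\mathsf m$, write $F=\cO(\mathsf m)$ if $|\partial_s^i\partial_y^\alpha F|\le C_{i,\alpha}\,\mathsf m\,r^{-i}\lambda^{-|\alpha|}$ for all $i,\alpha$. Since $\partial_s\xi=\xi/r$, $\partial_s\eta=-\eta/r$ and $\partial_y\xi=\partial_y\eta=y/r$, each of $r,1+\xi,1+\eta,\lambda,w_0$ is $\cO$ of itself. By \eqref{basic},
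\begin{equation}\label{Z}
\begin{gathered}
Zs=1+\cO(r^{-1}),\qquad Zy=\frac{p(\xi)-p(\eta)}r\,y=\cO(\lambda^{-1}),\\
Zr=\frac sr+\cO(r^{-1}),\qquad Z\ell=\cO(r\lambda^{-4}).
\end{gathered}
\end{equation}
Hence $Z$ maps $\cO(\mathsf m)$ to $\cO(\mathsf m/r)$, and $\nabla^2U=O(\lambda^{-2})$. Note also that every spacelike function $u$ satisfies
\begin{equation}\label{cone}
2Z(u-U)+|\nabla(u-U)|^2<w_0+\nu\le C\lambda^{-2}.
\end{equation}

The term $\nu$ is as large as $w_0$ where $|s|\lesssim\rho$. We remove it with the correction
\[
h=\frac{15}{4\lambda_1}\arctan\frac s{\lambda_1}=\cO(\lambda^{-1}),\qquad\lambda_1=(\rho^2+r)^{1/2}.
\]
Indeed $Z\lambda_1=\cO(\lambda^{-1})$ and $s^2+\lambda_1^2=r^2+r$, so $E:=2Zh-\nu=\cO(\lambda^{-3})$.

\begin{lemma}\label{expand}
For $\phi\in C^2$ define, pointwise,
\begin{align*}
[\phi]&=\lambda|\nabla\phi|+\lambda^2|\nabla^2\phi|+\lambda^2|Z\phi|+\lambda^3|\nabla Z\phi|,\\
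\cL\phi&=ZZ\phi+w_0\Delta\phi-2\Delta U\,Z\phi-\tfrac12\nabla w_0\cdot\nabla\phi .
\end{align*}
Wherever $[\phi]\le1$, we have
\begin{equation}\label{exp}
\cM[U+h+\phi]=\cL\phi+O\big(\lambda^{-4}[\phi]^2+\lambda^{-3}r^{-1}\big).
\end{equation}
Moreover $\cL\ell\ge c\lambda^{-4}-C\lambda^{-2}r^{-2}$.
\end{lemma}

\begin{proof}
From \eqref{basic} and $qd'=-(1-2\mu)d$ we get, with $D=1/d$,
\[
r\Big(\Delta U-\frac{Zw_0}{2w_0}\Big)=\frac{q(\xi)-q(\eta)}{2(\xi+\eta)}-\frac{D(\xi)-D(\eta)}{2(D(\xi)+D(\eta))}+\frac{(\mu D)(\xi)-(\mu D)(\eta)}{D(\xi)+D(\eta)}=O(r^{-1}).
\]
Thus $w_0\Delta U-\frac12Zw_0=O(\lambda^{-2}r^{-2})$. For $v=h+\phi$ we have
\[
W^2_{U+v}=w_0-2Z\phi-E-|\nabla v|^2,\qquad Z|\nabla v|^2=2\nabla v\cdot\nabla Zv-2\nabla^2U(\nabla v,\nabla v).
\]
Insert this into \eqref{M}. We have $ZE=O(\lambda^{-3}r^{-1})$, $\nabla^jh=O(\lambda^{-1-j})$, $\nabla Zh=O(r^{-3}+\lambda^{-4})$ and $\nabla\omega=O(r^{-2})$. So every term that contains $h$, $E$ or $\omega$ is $O(\lambda^{-3}r^{-1})$. Among the other terms, those linear in $\phi$ form $\cL\phi$. Those of higher degree do not involve $ZZ\phi$ and are $O(\lambda^{-4}[\phi]^2)$. This proves \eqref{exp}.

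For the last claim we may assume $\eta\le\xi$ by symmetry. Then $\xi\simeq r$, $\lambda^2\simeq r(1+\eta)$ and $Zr=1+O((1+\eta)/r)$. Up to errors $O(\lambda^{-2})$, the four terms of $r^2\cL\ell$ are
\[
-2\mu-2q\mu',\qquad4d\,(\zeta\psi')',\qquad4\mu^2,\qquad2\zeta d\,\psi'^2,
\]
evaluated at $\zeta=\eta$. Now apply \eqref{Sigma}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{bar} for $|b|=1$]
Let $\chi=r^{3/2}\lambda^{-3}$. The quantities $\chi$, $[\chi]$ and $[\ell]$ are bounded. By \eqref{Z},
\[
ZZr^{3/2}=r^{-1/2}\big(\tfrac32-\tfrac34s^2r^{-2}+O(r^{-1})\big),
\]
and so $\cL\chi\ge\frac12\lambda^{-3}r^{-1/2}-C\lambda^{-4}$ for large $r$. Fix a small $\eps>0$ and put $\hat\ell=\ell+\eps\chi$. Lemma \ref{expand} gives $\cL\hat\ell\ge c\lambda^{-3}r^{-1/2}$ for large $r$. Since $\lambda^{-4}\le C\lambda^{-3}r^{-1/2}$, we can fix $0<\alpha<1/4$ so small that $\phi=\mathrm e^{-\alpha\hat\ell}\simeq\lambda^{-2\alpha}$ satisfies
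\[
\cL\phi=-\alpha\phi\,\cL\hat\ell+\alpha^2\phi\big((Z\hat\ell)^2+w_0|\nabla\hat\ell|^2\big)\le-c\,\phi\,\lambda^{-3}r^{-1/2},\qquad[\phi]\le C\phi .
\]
The error in \eqref{exp} is $o(\phi\lambda^{-3}r^{-1/2})$. Hence $V^\pm=U+h\pm\phi$ has $W^2_{V^\pm}=(1+o(1))w_0$ and $\mp\dv J_{V^\pm}\ge c\phi r^{-1/2}\ge cr^{-1}$ for large $r$.
\end{proof}

The same computation shows that, for $|b|=1$, large $r$ and $[\Phi]\le1/2$,
\begin{equation}\label{pert}
\cM[V^-+\Phi]\ge\cL\Phi-C\lambda^{-4}[\Phi]^2 .
\end{equation}

\subsection{Height estimate and convergence at infinity}

Let $\epsilon(L)=\max_\pm\sup_{r\ge L}|V^\pm-U_b|$, so that $\epsilon(L)\to0$. By rotational symmetry, $\epsilon(L)$ and the constants in the next lemma do not depend on the direction of $b$.

\begin{lemma}[\textbf{Height estimate}]\label{flux}
Given $|b|\le1$ and $\cF_0$, there is $L_0$ with the following property. Let $L\ge L_0$ and let $\Omega\supset\overline{B_L}$ be open and bounded. Let $u$ be maximal on $\Omega\setminus B_L$ and continuous up to $\partial\Omega$. Suppose that $|\cF(u)|\le\cF_0$ and $|u-U_b-a|\le D$ on $\partial\Omega$. Then
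\[
\min_{\partial B_L}|u-U_b-a|\le D+2\epsilon(L),\qquad\sup_{\Omega\setminus B_L}|u-U_b-a|\le D+CL .
\]
\end{lemma}

\begin{proof}
Since $r^{-5/2}$ is not integrable at infinity, the flux $\cF^\pm_L$ of $J_{V^\pm}$ through $\partial B_L$ tends to $\mp\infty$. Choose $L_0$ so that $\mp\cF_L^\pm>\cF_0$ for $L\ge L_0$. Let $w=u-V^-$, and suppose that $\max_{\partial B_L}w<\min_{\partial\Omega}w$. Take a smooth nonincreasing $\varsigma\ge0$ with $\varsigma(w)=1$ on $\partial B_L$ and $\varsigma(w)=0$ near $\partial\Omega$. The map $\nabla u\mapsto J_u$ is monotone, so
\[
\cF_L^--\cF(u)=\int_{\Omega\setminus B_L}\Big(\varsigma'(w)\,\nabla w\cdot(J_u-J_{V^-})-\varsigma(w)\dv J_{V^-}\Big)\le0,
\]
which is false. Therefore $\max_{\partial B_L}(u-U_b-a)\ge-D-2\epsilon(L)$. In the same way, the minimum is at most $D+2\epsilon(L)$. This proves the first bound, as $\partial B_L$ is connected. The oscillation of $u-U_b$ on $\partial B_L$ is at most $CL$, and comparison with translates of $V^\pm$ gives the second bound.
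\end{proof}

\begin{lemma}\label{conv}
Let $u$ be maximal for large $r$. Suppose that either
\begin{itemize}
\item[(i)] $u=b\cdot x+O(r^\alpha)$ with $|b|<1$ and $0\le\alpha<1$, or
\item[(ii)] $u-U_b$ is bounded and $|b|=1$.
\end{itemize}
Then $u-U_b$ has a finite limit at infinity.
\end{lemma}

\begin{proof}
(i) By (F3), $u(R\,\cdot)/R\to b\cdot x$ smoothly on annuli. Since $\cM[U_b]=O(r^{-3})$, with corresponding bounds on derivatives, Schauder estimates for $w=u-U_b$ give $\nabla^jw=O(r^{\alpha-j})$ for $j\le2$. The equation then yields $\Delta_bw=O(r^{2\alpha-3})$. For any $\alpha'\in(2\alpha-1,1)$ this Poisson equation has a solution that is $O(r^{\alpha'})$, see \cite{Me}. A sublinear harmonic function on an exterior domain of $\R^3$ is $a+O(r^{-1})$, so $w=a+O(r^{\alpha'})$. Finitely many repetitions give $\alpha'<0$.

(ii) Let $w=u-V^-$ and $a=\liminf_{r\to\infty}w$. Choose $x_j\to\infty$ with $w(x_j)\to a$, and set $\Lambda_j=\lambda(x_j)$. It suffices to show that $\max_{\{\lambda=\Lambda_j\}}w\to a$, because comparison with $V^+$ between these level sets then gives $\limsup w\le a$. So suppose that, along a subsequence, $w(\bar x_j)\ge a+\eps_0$ with $\lambda(\bar x_j)=\Lambda_j$ and $\eps_0>0$.

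We first find coordinates in which $\cL$ is uniformly elliptic. Let
\[
Y=y\exp\Big(\frac1{\xi+4}+\frac1{\eta+4}\Big)=\cO(\lambda).
\]
For fixed $s$ this is a radial map, and the eigenvalues of $\partial Y/\partial y$ lie in $[3/4,2]$. Also $ZY=r^{-1}(\varpi(\xi)-\varpi(\eta))Y$, where $\varpi=p-q(\zeta+4)^{-2}=O(\zeta^{-2})$. Hence $ZY=\cO(r\lambda^{-3})$. Use the coordinates $z=(z_1,z')=(s/\Lambda_j^2,Y/\Lambda_j)$. On each compact subset of $\{z\ne0\}$ and for large $j$, we have $\lambda\simeq\Lambda_j$, $[z_i]\le C$ and $|ZZz_i|\le C\lambda^{-4}$. So a smooth function $\Phi(z)$ satisfies $[\Phi]\le C(|D\Phi|+|D^2\Phi|)$ and
\[
\Lambda_j^4\cL\Phi=a^{ik}\Phi_{ik}+O(|D\Phi|),\qquad a^{ik}=\Lambda_j^4\big(Zz_i\,Zz_k+w_0\nabla z_i\cdot\nabla z_k\big).
\]
The matrix $a^{ik}$ is bounded. It is uniformly positive, since $\Lambda_j^2Zz_1\to1$, $\partial_yz_1=0$, and $\Lambda_j\partial_yz'$ is uniformly invertible.

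Let $w_j(z)$ denote $w$ in the $j$-th coordinates, and let $w_*(z)=\liminf_{j\to\infty,\,\tilde z\to z}w_j(\tilde z)$. This function is lower semicontinuous on $\R^3\setminus\{0\}$ and attains its minimum $a$. We show by Hopf's argument that $w_*\equiv a$. Otherwise some closed ball $\overline{B_\varrho(z^0)}\not\ni0$ meets $\{w_*=a\}$ in exactly one point $z^1$, which lies on its boundary. Let $B'$ be a small ball about $z^1$, and let
\[
\Phi=\eps\big(\mathrm e^{-K|z-z^0|^2}-\mathrm e^{-K\varrho^2}\big).
\]
Choose first $K$ large and then $\eps$ small. By \eqref{pert}, $\cM[V^-+\Phi]>0$ on $B'$ for large $j$. Moreover $w_*-\Phi>a$ on $\partial B'$, and $w_*-\Phi=a$ at $z^1$. So $w_j-\Phi$ has an interior minimum in $B'$ for some large $j$. At that point $0=\cM[u]\ge\cM[V^-+\Phi]>0$, a contradiction.

Finally, \eqref{cone} gives $\partial_{z_1}(u-U)+c|D_{z'}(u-U)|^2\le C$ on compact subsets of $\{z\neq0\}$. Thus the derivative of $u-U$ in each direction $(1,v)$ with $|v|\le1$ is at most $C$. Let $\bar z\ne0$ be a limit point of $z(\bar x_j)$. We may assume that $z(\bar x_j)\to\bar z$ along the subsequence used to define $w_*$. Since $w=u-U+o(1)$, we obtain $w_*(\bar z-(\tau,0))\ge a+\eps_0-C\tau$ for small $\tau>0$. This contradicts $w_*\equiv a$.
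\end{proof}

\section{Asymptotics of an arbitrary maximal end}\label{s4}

In this section $M$ is a maximal graph $t=u(x)$, smooth on $\{r\ge R_0\}$ with $R_0\ge1$. Constants may depend on $u$. They never depend on the parameters $e\in\Sp$ and $\gamma\ge1$ introduced next.

\subsection{Boosted charts}

Let $\beta=\sqrt{1-\gamma^{-2}}$. For $\rho\ge1$ define the time delay
\[
F(s,\rho)=\int_0^s\Big(n\big(\sqrt{\tau^2+\rho^2}\big)-1\Big)d\tau=2\arsinh\frac s\rho+O(1),\qquad|\partial_\rho F|\le\frac C\rho .
\]
With a constant $t_0$ chosen below, put $\bar t=t-t_0-F$. Introduce coordinates $(z^0,z)$, where $z=z_\parallel e+z_\perp\in\R^3$, by
\begin{equation}\label{chart}
\bar t=\gamma^2(z^0+\beta z_\parallel),\qquad s=\gamma^2(z_\parallel+\beta z^0),\qquad y=\gamma z_\perp .
\end{equation}
Then $v:=\bar t-s=(z^0-z_\parallel)/(1+\beta)$. The flat metric $\mathfrak g_0=-(dz^0)^2+dz^2$ satisfies $\gamma^2\mathfrak g_0=-dv^2-2\,ds\,dv+dy^2$, whereas
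\[
-dt^2+n^2dx^2=-(dv+\partial_\rho F\,d\rho)^2-2n\,ds\,(dv+\partial_\rho F\,d\rho)+n^2dy^2 .
\]
In the new coordinates $|dv|\le C$, $|ds|\le C\gamma^2$ and $|dy|\le C\gamma$. Therefore
\begin{equation}\label{close}
|\gamma^{-2}\mathfrak g-\mathfrak g_0|\le C/|z_\perp|\qquad\text{for }|z_\perp|\ge1 .
\end{equation}

Fix a large $K_0\ge R_0$. In each plane $z_\perp=\mathrm{const}$ with $|z_\perp|\ge K_0$, the hypersurface $M$ is a properly embedded spacelike curve. So over $\{|z_\perp|\ge K_0\}$ it is a graph $z^0=f(z)$ with $|Df|\le1+C/|z_\perp|$. There $z^0>f$ is equivalent to $t>u$, because $\partial_{z^0}$ is future timelike. Let $t_0$ be the mean of $u$ on the circle $\{s=0,\rho=K_0\gamma\}$. Then $f$ vanishes at some point with $|z|=K_0$. Extend $f$ to each disc $\{z_\parallel=\mathrm{const},|z_\perp|<K_0\}$ linearly along radii, with its boundary mean as the value at the centre. The resulting function $f$ on $\R^3$ is $C$-Lipschitz and depends continuously on $(e,\gamma)$.

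\subsection{Approximation by flat maximizers}

A line is not a removable singularity for the maximal surface equation. The next proof therefore uses the equation inside the tube, where \eqref{close} gives no information.

\begin{lemma}\label{approx}
Let $\delta=1/48$. For every large $R$ there is a maximizer $g$ on $B_R$ with $|f-g|\le CR^{1-\delta}$ on $B_R$.
\end{lemma}

\begin{proof}
Divide $z^0$, $z$ and $f$ by $R$, keeping their names, so that $|f|\le C$ on $B_4$. Put
\[
\sigma=R^{-1/2},\qquad\eps=R^{-1/4},\qquad T=\{|z_\perp|<\sigma\}=\{\rho<\rho_0\},\qquad\rho_0=\gamma R\sigma=\gamma/\sigma .
\]
Outside $T$, the metric $(\gamma R)^{-2}\mathfrak g$ is $C\sigma$-close to $\mathfrak g_0$. Inside $T$ we redefine the chart, using $F(s,\rho_0)$ in place of $F$. Let $\tilde n=n\big(\sqrt{s^2+\max(\rho,\rho_0)^2}\big)\le n$. The computation leading to \eqref{close} shows that $(\gamma R)^{-2}(-dt^2+\tilde n^2dx^2)$ is $C\sigma$-close to $\mathfrak g_0$ almost everywhere. In $T\cap\{|s|\ge\gamma\rho_0\}$ we have $\gamma^2(n^2-\tilde n^2)\le C\gamma^2\rho_0^2|s|^{-3}\le C\sigma$. So $(\gamma R)^{-2}\mathfrak g$ itself is $C\sigma$-close to $\mathfrak g_0$ outside
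\[
\mathcal B=\{\rho\le\rho_0,\ |s|\le\gamma\rho_0\}=\{|z_\perp|\le\sigma,\ |z_\parallel+\beta z^0|\le\sigma\}.
\]

\emph{Step 1: the competitor.} On $\{|z_\perp|\ge\eps\}$ the function $f$ is $(1+C\eps)$-Lipschitz. Indeed, a segment with endpoints in this set that meets $T$ has length at least $\eps$, and a detour around $T$ adds at most $C\sigma$. Let $\bar f$ be a $1$-Lipschitz extension of $f/(1+C\eps)$ from this set to $\R^3$. Then $|f-\bar f|\le C\eps$ on $B_4$. Let $g$ be the maximizer on $B_1$ with boundary values $\bar f$, extended by $\bar f$. Fix $C_1$ and $C_2$ such that $g_k=(1-\eps)g+k$ satisfies $g_k\ge f+\eps$ on $B_4\setminus B_1$ for $k\ge C_1\eps$, and $g_{C_2}>f$ on $B_1$. Let $C_1\eps\le k\le C_2$.

The graph $\Gamma$ of $g_k$ has slope at most $1-\eps$, and the lines $x=\mathrm{const}$ have direction $(1,-\beta e)$. So $\Gamma$ is also a locally Lipschitz graph $t=V(x)$ over $\R^3$. Since $\sigma\ll\eps$, we have $|\nabla V|\le\tilde n\le n$.

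The function $z_\parallel+\beta g_k$ increases in $z_\parallel$ at a rate of at least $\eps$. Hence the set $\{|z_\perp|\le\sigma,\ |z_\parallel+\beta g_k|\le3\sigma\}$ has diameter at most $C\sigma/\eps<1$, and it misses $\partial B_\varrho$ for some $\varrho\in\{2,3\}$. Let $\Omega$ be the $x$-projection of the part of $\Gamma$ over $B_\varrho$. On that part $|s|\le C\gamma^2R$ and $|v|\le CR$.

We claim that $u<V$ on $\partial\Omega$. Outside $T$ this follows from $f<g_k$. From a point of $\Gamma$ over $\partial B_\varrho\cap T$, move radially to $\partial T$ while lowering $z^0$ by $2\sigma$. This segment avoids $\mathcal B$, so it is past timelike, and it ends above the graph of $f$. Since $t-u$ is monotone along timelike curves, the claim follows.

\emph{Step 2: comparison of areas.} For a large constant $K$ let
\[
A=\{x\in\Omega:\ r>R_0,\ 0<u-V<KR\},\qquad\Psi=\min\big((u-V)_+,KR\big).
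\]
By concavity of the area integrand and $\dv J_u=0$,
\begin{equation}\label{area}
\int_A\omega(W_V-W_u)\le\int_{\Omega\setminus B_{R_0}}J_u\cdot\nabla\Psi\le CR,
\end{equation}
because only $\partial B_{R_0}$ can contribute a boundary term.

We next bound the area of $M$ over $A\cap T$. On a line $y=\mathrm{const}$ with $R_0<\rho<\rho_0$, let $I$ be the smallest interval containing the points of $A$. Then $|I|\le C\gamma^2R$, and $|v|\le CR$ on $M$ over the endpoints of $I$. Hence
\[
\int_I(n-\partial_su)=\int_I(\tilde n-\partial_su)+\int_I(n-\tilde n)\le CR+C\log(\rho_0/\rho).
\]
As $W_u^2\le2n(n-\partial_su)$, the Cauchy--Schwarz inequality gives $\int_IW_u\le C\gamma R\,(1+\log(\rho_0/\rho))$. The lines with $\rho\le R_0$ contribute at most $C\gamma^2R$ in total. Therefore $\int_{A\cap T}\omega W_u\le C\sigma^2(\gamma R)^3$.

In a plane $y=\mathrm{const}$ outside $T$, each component of $\{f>g_k\}\cap B_1$ carries an arc of $M$ and an arc of $\Gamma$ with the same endpoints. The two arcs have the same $x$-projection. On both $|v|\le CR$, so $u-V<KR$ there if $K$ is large. Thus the parts of $M$ and $\Gamma$ over $A\setminus T$ are exactly the graphs of $f$ and $g_k$ over $(\{f>g_k\}\cap B_1)\setminus T$.

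Write $\mathsf a(g)=\sqrt{1-|Dg|^2}$. After division by $(\gamma R)^3$, the area densities of these graphs are bounded. Where $|z_\perp|\ge\eps$ they equal $\mathsf a(\bar f)$ and $\mathsf a(g)$ up to $O(\sqrt\eps)$. So \eqref{area} gives
\[
\int_{\{f>g_k\}\cap B_1}\big(\mathsf a(g)-\mathsf a(\bar f)\big)\le C\sqrt\eps .
\]
Integrate over $k\in[C_1\eps,C_2]$. With $H=(\bar f-g)_+$ we obtain
\begin{equation}\label{weighted}
\int_{B_1}H\,\big(\mathsf a(g)-\mathsf a(\bar f)\big)\le C\sqrt\eps .
\end{equation}

\emph{Step 3: conclusion.} The Hessian of $P\mapsto\sqrt{1-|P|^2}$ is at most $-\mathrm{Id}$. Comparing the maximizer $g$ with $g+\frac12(H-k)_+$ therefore gives
\[
\int_{\{H>k\}}\big(\mathsf a(g)-\mathsf a(\bar f)\big)\ge\frac14\int_{\{H>k\}}|DH|^2\qquad(k>0).
\]
Integrating in $k$ and using \eqref{weighted}, we get $\int H|DH|^2\le C\sqrt\eps$. Poincar\'e's inequality for $H^{3/2}$ gives $\int H^3\le C\sqrt\eps$. Since $H$ is $2$-Lipschitz, $(\sup H)^6\le C\sqrt\eps$, that is, $\sup H\le CR^{-1/48}$. The same argument with $(1-\eps)g-k$ and reversed inequalities bounds $(g-\bar f)_+$.
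\end{proof}

Return to the coordinates \eqref{chart}. Let $l_R$ be the $L^2(B_R)$-projection of $f$ onto the affine functions, and define the \emph{slope} and the \emph{excess}
\[
\Pi(R)=Dl_R,\qquad\mathsf E(R)=R^{-1}\sup_{B_R}|f-l_R| .
\]
Take any sequences $R_j\to\infty$ and $(e_j,\gamma_j)$. By Lemma \ref{approx}, (F1) and (F2), every limit of the functions $f(R_j\,\cdot)/R_j$ is affine with slope at most $1$. Hence, uniformly in $(e,\gamma)$,
\begin{equation}\label{flat}
\mathsf E(R)\to0\quad(R\to\infty),\qquad|\Pi(R)|\le2\quad\text{for large }R .
\end{equation}

\begin{lemma}\label{slope}
Let $R_1$ be sufficiently large. If $|\Pi(R_1)|\le1/2$ for some $(e,\gamma)$, then $u=b\cdot x+O(r^{1-\delta})$ for some $|b|<1$.
\end{lemma}

\begin{proof}
Suppose that $R\ge R_1$ and $|\Pi(R)|\le3/4$. The maximizer $g$ of Lemma \ref{approx} is within $R(\mathsf E(R)+CR^{-\delta})$ of $l_R$. By \eqref{flat} and (F1) it is smooth on $B_{3R/4}$. By (F3) and Schauder estimates for $g-l_R$, we have $R|D^2g|\le C(\mathsf E(R)+R^{-\delta})$ on $B_{R/2}$. Taylor's theorem now gives a fixed $\theta\in(0,1/2)$ with
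\begin{equation}\label{decay}
\mathsf E(\theta R)\le\tfrac12\mathsf E(R)+CR^{-\delta}.
\end{equation}
Also $|\Pi(R')-\Pi(R)|\le C\mathsf E(R)$ for $\theta R\le R'\le R$.

If $R^*>R_1$ were the first radius with $|\Pi(R^*)|=3/4$, then summing \eqref{decay} over the radii $\theta^iR^*\ge R_1$ would give
\[
|\Pi(R^*)-\Pi(R_1)|\le C\big(\mathsf E(R^*)+R_1^{-\delta}\big)<1/4 .
\]
This is impossible, so \eqref{decay} holds for all $R\ge R_1$. Iterating it from infinity gives $\mathsf E(R)\le CR^{-\delta}$. Hence $f=\Pi_\infty\cdot z+O(|z|^{1-\delta})$ with $|\Pi_\infty|\le3/4$. By \eqref{chart}, the spacelike plane $z^0=\Pi_\infty\cdot z$ has the form $\bar t=b\cdot x$ with $|b|<1$. As $F=O(\log r)$, the claim follows on $\{\rho\ge K_0\gamma\}$, with a constant that may now depend on $\gamma$. It extends to the tube because $u$ is Lipschitz.
\end{proof}

\subsection{Proof of the exterior Bernstein theorem}

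\begin{proof}[Proof of Theorem \ref{ext}]
The pair $(b,a)$ is unique because $U_b=b\cdot x+O(\log r)$. Fix a large $R_1$. If $|\Pi(R_1)|\le1/2$ for some $(e,\gamma)$, then Lemmas \ref{slope} and \ref{conv}(i) finish the proof. So assume that $|\Pi(R_1)|>1/2$ for all $(e,\gamma)$. The maps
\[
\Xi_\gamma:\Sp\to\Sp,\qquad e\mapsto\Pi(R_1)/|\Pi(R_1)|
\]
are then all homotopic.

For $\gamma=1$ we have $z=x$, and $f=u-t_0-F$ outside the tube. So on $B_{R_1}$ the functions $f$ for different $e$ differ by a constant plus $O(\log R_1)$. Their slopes differ by $O(R_1^{-1}\log R_1)<1/2$. Thus $\Xi_1$ takes values in a hemisphere, and every $\Xi_\gamma$ has degree zero. A map of $\Sp$ without fixed points is homotopic to the antipodal map. Hence each $\Xi_\gamma$ has a fixed point $e_\gamma$.

Let $\gamma$ be large and use the chart with $e=e_\gamma$, so that $\Pi(R_1)\cdot z=|\Pi(R_1)|z_\parallel$. Recall that $f$ vanishes at a point with $|z|=K_0$. At the points of $M$ with $|z_\perp|=K_0$ and $z_\parallel=\pm R_1/2$, \eqref{chart} and \eqref{flat} therefore give
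\[
\pm s/\gamma^2=R_1/2\pm\beta f\ge R_1/2-2R_1\mathsf E(R_1)-2K_0>3 .
\]
So the part of $M$ over the cylinder $\mathcal C=\{\rho=K_0\gamma,\ |s|\le3\gamma^2\}$ lies over $B_{R_1}$, where $|v|\le C$. In other words, $|u-t_0-s-F|\le C$ on $\mathcal C$. On $\mathcal C$ we have $\xi\eta=K_0^2\gamma^2$ and $\xi,\eta\le C\gamma^2$, so $\xi$ and $\eta$ are bounded away from zero. Both $F$ and $U_e-s$ therefore equal $\log(\xi/\eta)+O(1)$ there. Thus $w=u-U_e-t_0$ satisfies $|w|\le C$ on $\mathcal C$.

In the region $\{\rho\le K_0\gamma,\ \gamma^2\le|s|\le3\gamma^2\}$ we have $\lambda\simeq\gamma$ and $\nabla U_e=e+O(1/\gamma)$. By \eqref{cone}, any vector $\mathbf v=e+O(1/\gamma)$ satisfies
\[
\mathbf v\cdot\nabla w\le Zw+\tfrac12|\nabla w|^2+\tfrac12|\mathbf v-\nabla U_e|^2\le C\gamma^{-2}
\]
in that region. Each point of the discs $\{s=\pm2\gamma^2,\rho\le K_0\gamma\}$ can be reached from $\mathcal C$, and can be joined to $\mathcal C$, by segments of length $O(\gamma^2)$ with such directions. Hence $|w|\le C$ on the whole boundary of
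\[
\Omega_\gamma=\{|s|<2\gamma^2,\ \rho<K_0\gamma\}.
\]
By Lemma \ref{flux}, the oscillation of $u-U_{e_\gamma}$ on $\Omega_\gamma\setminus B_{L_0}$ is bounded independently of $\gamma$. Let $\gamma\to\infty$ along a sequence for which $e_\gamma$ converges to some $b$. Then $u-U_b$ is bounded, and Lemma \ref{conv}(ii) applies.
\end{proof}

\section{Entire maximal hypersurfaces in Schwarzschild}\label{s5}

\subsection{Asymptotic data and a priori properties}

A future directed causal curve can cross an entire hypersurface only from below to above. So entire hypersurfaces are acausal.

\begin{lemma}\label{data}
An entire maximal hypersurface $M=\{\T=f\}$ lies in $\{\hat r\ge3/2\}$ and has two data. If its right datum is $+\infty$, then $M\subset\{\T>\X\}$. Its data are neither $(+\infty,-\infty)$ nor $(-\infty,+\infty)$.
\end{lemma}

\begin{proof}
In the black hole, $\X$ is bounded wherever $t$ is bounded, and over a bounded range of $\X$ the graph $M$ stays away from $\hat r=0$. So for small $c$ the inner solution lies in the future of $M$. Increase $c$. A first contact would be an interior tangency, and the strong maximum principle would force $M$ to contain the inner solution, which is impossible. Letting $c\to c_*$, and using all translates in $t$, we get $\hat r\ge3/2$. The white hole is treated by time reversal.

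Every static line in $\rI$ enters both the past and the future of any given point of $\rI$. So if $M$ meets $\rI$, then $M\cap\rI$ is a graph over $\{r>1/2\}$, and Theorem \ref{ext} provides a finite datum. Otherwise the datum is $\pm\infty$. If it is $+\infty$, then $M$ avoids $I^-(\rI)=\{\T<\X\}$. As $f-\X$ is strictly decreasing in $\X$, we get $M\subset\{\T>\X\}$. In the same way, a left datum $-\infty$ forces $M\subset\{\T<\X\}$. This excludes $(+\infty,-\infty)$, and the other pair is excluded by symmetry.
\end{proof}

\begin{lemma}\label{dist}
Let $M=\{\T=f\}$ be entire and maximal, with no datum equal to $-\infty$. Let $\tau_M(\mathrm q)\ge0$ be the Lorentzian distance from $M$ to $\mathrm q$.
\begin{itemize}
\item[(i)] The set $J^-(K)\cap\{\T\ge f\}$ is compact for every compact $K$. In particular $\tau_M$ is continuous, and where it is positive it is realized by a geodesic.
\item[(ii)] The restriction of $\tau_M$ to a maximal hypersurface $S$ has no positive interior local maximum.
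\item[(iii)] Along an end of $M$ with datum $+\infty$ we have $\hat r\to3/2$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The function $\T+|\X|$ is bounded above on $J^-(K)$, and it tends to $+\infty$ along both ends of $M$. For the datum $+\infty$ this follows from Lemma \ref{data}. For a finite datum it follows from \eqref{tortoise} and $|U_b|\le r+\log r+C$. Since $J^-(K)$ stays away from the future singularity, the set is compact.

(ii) At such a maximum, a timelike geodesic locally maximizes length between $M$ and $S$, so its index form is semidefinite. The trace of this form over a parallel orthonormal normal frame vanishes, because $\mathrm{Ric}=0$ and both mean curvatures vanish. So the fields of the frame lie in the kernel of the form, and they are Jacobi fields. Hence the electric part $E$ of the Weyl tensor with respect to the tangent of the geodesic vanishes. But the Kretschmann scalar is $8(|E|^2-|B|^2)=48\,\hat r^{-6}>0$, where $B$ is the magnetic part. This is a contradiction.

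(iii) Consider the right end. Fix $c<c_*$, and let $S$ be the closure of the outer solution. By Lemma \ref{data}, the horizon $\{\T=\X\}$ lies in the open set $I^-(M)$. One boundary sphere of $\Theta_aS$ lies on this horizon, and the other tends to the bifurcation sphere as $a\to\infty$. So for large $a$ we have $\tau_M=0$ on $\partial(\Theta_aS)$, and by (ii) on all of $\Theta_aS$. It follows that $\hat r\le\hat r_2(c)$ at the points of $M$ in the black hole with $t=a$. Since $t\to\infty$ along the end, letting $c\to c_*$ proves the claim.
\end{proof}

\subsection{Comparison and compactness}

\begin{proposition}\label{comp}
Let $M_1,M_2$ be entire and maximal. Suppose that at each end their data are either both $+\infty$, or of the form $(b,a_1)$ and $(b,a_2)$ with $a_1\le a_2$. Then $M_1\cap I^+(M_2)=\emptyset$.
\end{proposition}

\begin{proof}
Let $\tau=\tau_{M_2}$. By Lemma \ref{dist}(ii), it suffices to show that $\sup_{M_1}\tau$ is attained if it is positive. We examine the right end; the left end is symmetric.

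Suppose that both data are $+\infty$. As $\mathrm q$ goes to infinity in this end of $M_1$, we have $(\T-\X)(\mathrm q)\to0$. On $M_2$ the function $\T-\X$ is positive and decreasing in $\X$. So the points $\mathrm p\in M_2\cap J^-(\mathrm q)$ go to infinity in the same end, and $\hat r(\mathrm p)\to3/2$. The distance from $\mathrm p$ to $\mathrm q$ is at most $\int_{3/2}^{\hat r(\mathrm p)}k^{-1/2}d\hat r$. Hence $\tau(\mathrm q)\to0$.

Suppose that the data are finite, with graph functions $u_1,u_2$. Let $S$ be the part of $M_1$ over $\{r\ge1\}$ in $\rI$. We claim that $\sup_S\tau=\max_{\partial S}\tau$. Otherwise choose $\tau_0$ strictly between these numbers, and let
\[
c_0=\sup\{c\ge0:\ \tau(\Theta_{-c}\mathrm q)\ge\tau_0\text{ for some }\mathrm q\in S\}>0 .
\]
If $\tau(\Theta_{-c}\mathrm q)>0$, then $u_1-u_2>c$ at $\mathrm q$. Since $\lim(u_1-u_2)\le0$, the supremum is finite and is attained at some $\mathrm q_0$. As $\tau(\Theta_{-c}\mathrm q)\le\tau(\mathrm q)$, we have $\mathrm q_0\notin\partial S$. By maximality of $c_0$, we have $\tau\le\tau_0$ on $\Theta_{-c_0}S$. So $\tau$ has a positive interior maximum on this maximal hypersurface, contrary to Lemma \ref{dist}(ii).
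\end{proof}

\begin{lemma}\label{dir}
Let $|b|,|b'|\le1$. For every large $R$ and all $a,a'\in\R$, there is a compact achronal maximal graph in $\{\hat r\ge3/2\}$ whose boundary consists of the spheres $\{t=U_b+a,\ r=R\}\subset\rI$ and $\{t=U_{b'}+a',\ r=R\}\subset\rI'$.
\end{lemma}

\begin{proof}
The boundary values extend to a bounded acausal graph over $\{1/2<r\le R\}$. If $|b|=1$, use $U_b+a$ itself. If $|b|<1$, their Euclidean Lipschitz constant is less than $1$ for large $R$, and we use a Lipschitz extension. The two graphs and the bifurcation sphere form a compact acausal hypersurface $S$.

In $\{\hat r<3/2\}$, the area density of the level sets of $\varrho=\T^2-\X^2$, per unit of $t$ and solid angle, is $\hat r^2\sqrt k$. It has negative derivative in $\varrho$. Modify the two coefficients of $\mathfrak g$ in $\{\hat r<1\}$ so that they become smooth positive functions of $\varrho\in\R$ and this derivative stays negative. This gives a globally hyperbolic metric on $\R^2\times\Sp$. The domain of dependence of $S$ is precompact, since $\T\pm\X$ are bounded on it. So (F4) gives a solution. The sign of the mean curvature of the level sets of $\varrho$ excludes an interior maximum of $\varrho$ beyond the cylinders $\hat r=3/2$, as in \cite{ES} and \cite[Section 2]{Co}. Hence the solution lies in $\{\hat r\ge3/2\}$, where the metric is unchanged.
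\end{proof}

By achronality, such a solution meets each exterior region in a graph over $\{1/2<r\le R\}$. In what follows we read $(b,\pm\infty)$ as $\pm\infty$.

\begin{proposition}\label{cpt}
Let $a_j\to a$ and $a_j'\to a'$ in $[-\infty,\infty]$, where $a$ and $a'$ are not opposite infinities. Let $M_j$ be either entire maximal hypersurfaces with data $(b,a_j)$ and $(b',a_j')$, or the solutions of Lemma \ref{dir} with these parameters and radii $R_j\to\infty$. Then a subsequence converges smoothly on compact sets to an entire maximal hypersurface with data $(b,a)$ and $(b',a')$.
\end{proposition}

\begin{proof}
The $M_j$ lie in $\{\hat r\ge3/2\}$ and are graphs over domains that exhaust $\R\times\Sp$. The same is true of $\Theta_{c_j}M_j$ for any $c_j$, because $\X^2-\T^2\to\infty$ on the boundaries. By Arzel\`a--Ascoli, any such sequence subconverges to an achronal graph over $\R\times\Sp$.

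Let $u_j$ be the graph function of $M_j$ in $\rI$. Fix $x_0$ and take $c_j=-u_j(x_0)$. Every limit of $\Theta_{c_j}M_j$ meets $\rI$. By Lemma \ref{lines} and (F3) the convergence is smooth. Since the flux is invariant under $\Theta_c$, the numbers $\cF(u_j)$ are bounded.

Apply Lemma \ref{flux} with $\Omega=B_{R_j}$, or with arbitrarily large balls in the entire case. For each $L\ge L_0$ and large $j$ we obtain
\[
\sup_{r\ge L_0}|u_j-U_b-a_j|\le C,\qquad\min_{\partial B_L}|u_j-U_b-a_j|\le2\epsilon(L).
\]
The same holds in $\rI'$. Let $M$ be a subsequential limit of the $M_j$ themselves. By the first bound, $M$ meets $\rI$ if $a$ is finite. If $a=+\infty$ or $a=-\infty$, then $\rI$ lies in the past or the future of $M$, respectively. By the hypothesis on $a,a'$, Lemma \ref{lines} and (F3), the limit is spacelike and maximal and the convergence is smooth. If $a$ is finite, then $u-U_b$ is bounded for the limiting graph function $u$. It converges at infinity by Lemma \ref{conv}, and the second bound shows that its limit is $a$.
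\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{data}, the map is well defined and $\hat r\ge3/2$. It is surjective by Lemma \ref{dir} and Proposition \ref{cpt}. Given an admissible pair of data, we may reverse time if necessary and assume that neither datum is $-\infty$. Then Proposition \ref{comp}, applied in both orders, gives injectivity, and Lemma \ref{dist}(iii) gives the behaviour of the ends with infinite datum.

If both data are finite, Lemma \ref{dist}(i) and its time reverse apply. An inextendible causal curve cannot remain in a compact set in either direction, so it crosses $M$, and $M$ is Cauchy. If a datum is infinite, $M$ misses the static lines of one exterior region and is not Cauchy.
\end{proof}

\begin{proof}[Proof of Corollary \ref{fol}]
Write $M_\tau=\{\T=f_\tau\}$ for $\tau\in[-\infty,\infty]$. By uniqueness, $M_{+\infty}$ and $M_{-\infty}$ are the cylinders $\hat r=3/2$ in the black and the white hole. By Proposition \ref{cpt} and uniqueness, $f_\tau$ is continuous in $\tau\in[-\infty,\infty]$, locally uniformly on $\R\times\Sp$. By Proposition \ref{comp} and the strong maximum principle, it is strictly increasing in $\tau$. So $(\tau,\X,\vartheta)\mapsto(f_\tau(\X,\vartheta),\X,\vartheta)$ is a homeomorphism from $\R^2\times\Sp$ onto $\{\hat r>3/2\}$. Since the leaves are acausal, $\tau$ increases strictly along future directed causal curves.
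\end{proof}

\end{document}
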